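# Inter-Frame Decoding at the Random-Coding Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** A message split into short frames is easy to decode, but the known low-complexity ways of protecting the frames jointly are less reliable near capacity than one long random code. This paper removes that loss. For every discrete memoryless channel and every rate below capacity, a two-stage code attains the random-coding exponent with linear encoding time and linear expected decoding time. Above the critical rate, this exponent is the best possible for any code. If the decoding time must be polynomial for every received word, half of the random-coding exponent is attained. Near capacity, this is twice the Blokh–Zyablov exponent. Both results extend to broadcast without feedback. They rest on an inter-frame decoder that finds the message whenever the total information missing from the frames is within a fixed budget, however it is distributed among them.

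## I. Introduction

When a long message is broadcast as a sequence of short frames, the channel treats the frames unequally. Some carry more redundancy than they need and others carry less. Zeineddine and Mansour [1] proposed inter-frame coding to move redundancy to the frames that need it. They call such a scheme optimal if it succeeds once the shared redundancy matches the total demand of the frames, and they establish optimality for typical demands drawn from a geometric law. The benchmark behind their work is a single frame spanning the whole message, which they set aside because of its decoding complexity.

This paper asks whether short frames must lose anything against that benchmark. Rate does not decide the question, since many low-complexity schemes approach capacity. The error exponent does. A random code of length $n$ and rate $R$ has error probability at most $e^{-nE_r(R)}$ under maximum-likelihood (ML) decoding, and above the critical rate no code has a larger exponent [2], [3]. To match it, a decoder must also handle atypical demands.

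### A. Existing Solutions

The two-stage scheme protects the frames with an outer code. Forney [4] showed that it attains a positive exponent in polynomial time at all rates below capacity. Blokh and Zyablov [5] improved the exponent by using several levels of outer codes, and their exponent was later attained in linear time [6]. To the author's knowledge, it is the best exponent known near capacity for polynomial-time decoding on general channels. There it is one quarter of $E_r(R)$. Thommesen [7] showed that concatenated codes attain $E_r(R)$ under ML decoding, without an efficient decoder.

Sequential decoding measures complexity by its mean. A terminated convolutional code attains $E_r(R)$ if its rate before termination is $E_0(\rho)/\rho$, where $E_0$ is Gallager's function and $\rho$ is the optimal parameter [8]. The work of a sequential decoder then has a Pareto tail of index $\rho$ [9]. Above the critical rate $\rho<1$, so the mean work per bit is unbounded.

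Polar codes have near-linear complexity, but their known error bounds are subexponential in $n$ [10]. Later work on inter-frame coding [11] concerns throughput rather than the exponent.

### B. Proposed Approach

The transmitter here is a two-stage encoder. The receiver assigns a weight to every possible content of every frame. The *demand* of a frame is the negative logarithm of the weight of its true content. The decoder finds all messages whose total demand is within a budget.

The contribution has three parts.

1. For a Reed–Solomon outer code, the budget is essentially the whole outer redundancy, and the search takes subexponential time. A linear-time test makes the search unnecessary so often that its mean cost vanishes. This gives the exponent $E_r(R)$ in linear expected time.
2. For an algebraic-geometry outer code, the budget is half of the redundancy and the search always takes polynomial time. This gives the exponent $E_r(R)/2$.
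3. These exponents are compared with those of the existing solutions.

Several ideas are borrowed. Soft multiplicities are due to Koetter and Vardy [12]. Interpolation in derivatives that are never transmitted, using a backward Taylor formula and a weight restriction on monomials, comes from work on hard-decision list decoding of Reed–Solomon codes [13], [14]. These two preprints are cited from memory, and no statement from them is used. The differential equation is solved over prime fields as in Kopparty [15], and its solutions on curves are pruned by hashing as in Guruswami and Xing [16]. The acceptance test is of the type in [17].

Section II states the results and Section III gives the algorithms. Section IV contains the analysis, Section V the comparison, and Section VI the conclusions.

## II. Problem Setup

Logarithms are natural. Each receiver observes the transmission through one of finitely many discrete memoryless channels $W\in\mathcal W$, with input alphabet $\mathcal X$ and output alphabet $\mathcal Y$, and knows which one. There is no feedback. Independent block fading with finitely many states known at the receiver is included: a coherence block is one letter, and the state is part of the output. Define

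$$E_0(\rho,\mu,W)=-\ln\sum_y\Big(\sum_x\mu(x)W(y|x)^{1/(1+\rho)}\Big)^{1+\rho},$$

$$E_r(R)=\max_{\mu,\;0\le\rho\le1}\Big[\min_{W\in\mathcal W}E_0(\rho,\mu,W)-\rho R\Big].$$

This quantity is positive for $R<C=\max_\mu\min_W I(\mu,W)$. For one channel it is the random-coding exponent. The same is true when one channel is a degraded version of all the others.

Probabilities are over a uniform message and the channel noise. Time is counted in operations on $O(\log n)$-bit words. Real weights are treated as exact, since rounding their logarithms to $O(\log n)$ bits changes the probability bounds only by constant factors. Constants may depend on $\mathcal W$, $R$ and $\epsilon$.

**Theorem 1.** *Let $0<R<C$ and $\epsilon>0$. For infinitely many $n$ there is a code of length $n$ and rate at least $R$, encodable in time $O(n)$, with the following properties on every $W\in\mathcal W$.*

1. *The error probability is at most $e^{-n(E_r(R)-\epsilon)}$.*
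2. *The decoding time $\mathsf T$ is $O(n)$ except with probability $e^{-\Omega(n/\ln n)}$, and is always at most $e^{O(n/\ln^2n)}$.*

*In particular, $\mathbb E\,\mathsf T^j=O(n^j)$ for every fixed $j$.*

**Theorem 2.** *Let $0<R<C$ and $\epsilon>0$. For infinitely many $n$ there is a code of length $n$ and rate at least $R$ whose error probability on every $W\in\mathcal W$ is at most $e^{-n(E_r(R)/2-\epsilon)}$. Its description size, encoding time and worst-case decoding time are polynomial in $n$.*

Fix $\mu$ and $\rho>0$ attaining $E_r(R)$, and write $E_0=\min_WE_0(\rho,\mu,W)$. Choose $0<\eta<\min(\epsilon/2,E_r(R))$. The frames will have rate $r=E_0/\rho-\eta$, so that

$$r>R,\qquad \rho(r-R)>E_r(R)-\epsilon/2. \tag{1}$$

## III. Encoding and Decoding Algorithms

### A. The Frame Code

Each frame carries one element of $\mathbb F_q$.

**Lemma 1.** *There is $\gamma>0$ such that, for every large prime power $q$, there is a map $\phi:\mathbb F_q\to\mathcal X^b$ with $b=(1+o(1))(\ln q)/r$ and the following property. For each $W\in\mathcal W$ there are weights $\pi(x|y)$, proportional in $x$ to $W^b(y|\phi(x))^{1/(1+\rho)}$, such that $\sum_x\pi(x|y)\le1$ and*

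$$\mathbb E\,\pi(x|y)^{-\rho}\le1+e^{-\gamma b}. \tag{2}$$

*Here $x$ is uniform and $y$ is the channel output for $\phi(x)$.*

*Proof.* Fix an integer $J$, and put $M=\lceil q^{1/J}\rceil$, $b_0=\lceil(\ln M)/r\rceil$ and $b=Jb_0$. Draw words $c_1,\dots,c_M$ of length $b_0$ with independent letters of law $\mu$. Given an output $y$, let $\xi_i=W^{b_0}(y|c_i)^{1/(1+\rho)}$, and give word $i$ the weight $\xi_i/\sum_l\xi_l$. The mean of the $(-\rho)$th power of the weight of the transmitted word is

$$G_W=\frac1M\sum_y\sum_i\xi_i\Big(\sum_l\xi_l\Big)^\rho\ge1 .$$

Use $(\sum_l\xi_l)^\rho\le\xi_i^\rho+(\sum_{l\ne i}\xi_l)^\rho$, independence, and Jensen's inequality. This gives

$$\mathbb E\,G_W\le1+M^\rho e^{-b_0E_0}\le1+e^{-\rho\eta b_0}.$$

Hence some choice of words has $G_W-1\le|\mathcal W|e^{-\rho\eta b_0}$ for all $W$.

Represent $x$ by $J$ digits in base $M$, encode the digits separately, and multiply their weights. Since $M^J\le2^Jq$ and $\pi^{-\rho}\ge1$, we have $\mathbb E\,\pi^{-\rho}-1\le2^J(G_W^J-1)$. Thus (2) holds with $\gamma=\rho\eta/(2J)$. ∎

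Take $J$ so large that $M|\mathcal Y|^{b_0}\le\sqrt q$ for large $q$. All digit weights can then be tabulated in time $O(q)$.

### B. Encoding

Let $F/\mathbb F_q$ be a function field of characteristic $p$ and genus $g$, with distinct rational places $P_0$ and $P_\infty$. By the Riemann–Roch theorem, there is a differential $\omega$ with simple poles at these two places, no other poles, and residue $1$ at $P_0$. Its zero divisor $Z$ has degree $2g$. Let $P_1,\dots,P_N$ be the remaining rational places outside the support of $Z$.

The message determines a function $f$ in the Riemann–Roch space $\mathcal L(kP_\infty)$. Frame $a$ is

$$\phi\big(u_af(P_a)+v_a\big),\qquad a=1,\dots,N,$$

so $n=Nb$. The scramblers $u_a\in\mathbb F_q^*$ and $v_a\in\mathbb F_q$ are drawn independently and uniformly, and are then fixed as part of the code. Distinct messages differ in at least $N-k$ frames. Put

$$d=\lfloor p/\ln^2p\rfloor .$$

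**Code A (for Theorem 1).** Take $q=p$, $F=\mathbb F_p(X)$ and $\omega=dX/X$. This is the Reed–Solomon code of length $N=p-1$, and the messages are all polynomials of degree at most $k$. The length grows with $p$.

**Code B (for Theorem 2).** Take $q=p^2$, with $p$ a large fixed prime. There are function fields over $\mathbb F_{p^2}$ with $g\to\infty$ and at least $(p-1-o(1))g$ rational places [18]. For these, eventually $g\le2N/p$.

Code B uses a subset of $\mathcal L(kP_\infty)$. Expand $f=\sum_if_iT^i$ in a local parameter $T$ at $P_0$. Let $\Gamma\subseteq[0,k]$ be the set of orders at $P_0$ of the nonzero functions in $\mathcal L(kP_\infty)$, so that $|\Gamma|\ge k+1-g$. The coefficients indexed by $\Gamma$ can be chosen freely. Every other coefficient is a fixed linear function of earlier ones.

Cut $[0,k]$ into blocks of $p$ consecutive indices, the last possibly shorter. Put $h=2d+1$, and call a block *wide* if it contains more than $h$ elements of $\Gamma$.

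- In a block that is not wide, the coefficients indexed by $\Gamma$ are zero.
- In a wide block, the last $h$ coefficients indexed by $\Gamma$ are checks, and the other coefficients indexed by $\Gamma$ carry information.
- The checks equal the value of a function $\Psi$ on the block number and all information symbols up to and including that block.

The function $\Psi$ takes values in $\mathbb F_q^h$ and is drawn from an $N^2q^d$-wise independent family. A random polynomial over an extension field provides such a family, with polynomial description size and evaluation time. The number of information symbols is at least $k+1-g-h\lceil(k+1)/p\rceil$. The bases and local expansions used below have polynomial size and are stored with the code.

For both codes, $k$ is the least integer for which the rate is at least $R$. From now on $o(1)$ refers to $p\to\infty$, taken after $N\to\infty$ for Code B. In both cases

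$$k/N=R/r+o(1),\qquad gd\ln d\le N. \tag{3}$$

### C. Decoding

**Input:** The channel outputs $y_1,\dots,y_N$ of the frames. Put $\pi_a(x)=\pi(u_ax+v_a|y_a)$. Define the total demand of $f$ and the budget by

$$\kappa(f)=\sum_{a=1}^N\ln\frac1{\pi_a(f(P_a))},\qquad \Lambda=(N-k)\ln d-5N\ln\ln d .$$

ML decoding is the same as minimizing $\kappa$.

**Output:** A message, or a declaration of failure.

**Procedure:**

1. *Hard decisions (Code A only).* Call frame $a$ *clear* if some $x$ has $\pi_a(x)\ge1-e^{-\gamma b/2}$, and take this $x$ as its decision. Give the other frames arbitrary decisions. Run a Reed–Solomon decoder for $\tau=\lfloor N/\ln N\rfloor$ errors. Suppose it returns a message of finite demand that agrees with a clear decision in at least $N-\tau$ frames. Then output that message and stop.
2. *Interpolation.* Compute the differential equation of Theorem 3 below. Every message with $\kappa(f)\le\Lambda$ satisfies it.
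3. *Search.* List the messages that satisfy the equation, and output one of least demand. Declare failure if there are none.

## IV. Optimality Analysis

### A. From a Demand Budget to a Differential Equation

Define the derivation $\delta$ by $\delta f=df/\omega$, and put

$$Y_j(f)=\delta^jf/j!,\qquad \mathbf Y(f)=(Y_0(f),\dots,Y_d(f)).$$

The derivation does not decrease orders at $P_0$ or $P_\infty$. At a zero of $\omega$ of multiplicity $m$, it decreases orders by at most $m+1\le2m$. At every other place it preserves regularity. Therefore

$$Y_j(f)\in\mathcal L(kP_\infty+2jZ). \tag{4}$$

**Lemma 2.** *Each $P_a$, $1\le a\le N$, has a local parameter $t$ such that every $f$ regular at $P_a$ satisfies*

$$f\equiv f(P_a)-\sum_{j=1}^d(-t)^jY_j(f)\pmod{t^{d+1}} .$$

*Proof.* The differential $\omega$ has neither a zero nor a pole at $P_a$. Integrating the first $p-1$ terms of its expansion gives a local parameter $t$ with $\delta t=1+O(t^{p-1})$. Let $\Phi=\sum_{j=0}^d(-t)^jY_j(f)$. Its derivative telescopes:

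$$\delta\Phi=(-t)^d\,\delta Y_d(f)+O(t^{p-1})=O(t^d).$$

Since $d<p$, the coefficients of $t,\dots,t^d$ in $\Phi$ vanish. Its constant term is $f(P_a)$. ∎

In the next theorem, the cost of a multiplicity grows exponentially with its size. The multiplicities can therefore be proportional to log-likelihoods, and the resulting criterion involves only the total demand.

**Theorem 3.** *Let $d$ be sufficiently large, and assume $k\le N$ and $gd\ln d\le N$. Let $\pi_1,\dots,\pi_N$ be nonnegative functions on $\mathbb F_q$, each of sum at most $1$. In time $e^{O(d)}\,\mathrm{poly}(N,q)$ one can find a nonzero polynomial $Q(Y_0,\dots,Y_d)$ such that:*

1. *its total degree is at most $2d$, and its coefficients lie in $\mathcal L(\Theta P_\infty)$ with $\Theta\le Nd$;*
2. *$Q(\mathbf Y(f))=0$ for every $f\in\mathcal L(kP_\infty)$ with $\kappa(f)\le\Lambda$.*

*Proof.* Put $\lambda=\ln d$ and

$$s=\lfloor d/\lambda\rfloor,\quad \sigma=d/\lambda^4,\quad \Theta=Ns+g,\quad L=s(\lambda+3),\quad w^*=\lceil(d+1)L\rceil .$$

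Assign the multiplicities

$$m_a(x)=\big\lfloor s\max\{0,\ln(\sigma\pi_a(x))\}\big\rfloor .$$

They are at most $d$, and for each $a$ they satisfy

$$\sum_xm_a(x)\,e^{m_a(x)/s}\le d\sigma. \tag{5}$$

*The linear system.* For $c=(c_1,\dots,c_d)\in\mathbb Z_{\ge0}^d$, write $|c|=\sum_jc_j$ and $\mathrm{wt}(c)=\sum_jjc_j$. Let $A(w)$ count the vectors with $\mathrm{wt}(c)\le w$. Let $B(w)$ count those that also have $|c|\le L$.

For a given $w\le w^*$, allow in $Q$ the monomials $Y_0^{c_0}Y_1^{c_1}\cdots Y_d^{c_d}$ with

$$0\le c_0<s,\qquad |c|\le L,\qquad \mathrm{wt}(c)\le w .$$

The total degree is at most $s(\lambda+4)\le2d$. Each coefficient ranges over $\mathcal L(\Theta P_\infty)$, which has dimension greater than $Ns$. There are thus at least $Ns^2B(w)$ unknowns.

For every $a$ and $x$, expand the coefficients in the parameter $t$ of Lemma 2 and require

$$Q\Big(x-\sum_{j=1}^d(-t)^jY_j,\;Y_1,\dots,Y_d\Big)\equiv0\pmod{t^{m_a(x)}} \tag{6}$$

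as a polynomial identity in $Y_1,\dots,Y_d$. The substitution introduces $Y_j$ only together with $t^j$. Hence every term $t^iY^c$ on the left has $\mathrm{wt}(c)\le w+i$. With $m=m_a(x)$, condition (6) consists of at most $mA(w+m)$ homogeneous linear equations. Let $K(w)$ be the sum of these bounds over $a$ and $x$.

*Existence of a solution.* Put $z=e^{-1/s}$ and

$$\Xi=\sum_{w\ge0}A(w)z^w=\frac1{1-z}\prod_{j=1}^d\frac1{1-z^j}.$$

Since $\sum_{w\ge0}A(w+m)z^w\le e^{m/s}\,\Xi$, inequality (5) gives

$$\sum_{w\ge0}K(w)z^w\le Nd\sigma\,\Xi. \tag{7}$$

Now let $c_1,\dots,c_d,U$ be independent geometric variables on $\mathbb Z_{\ge0}$, with ratios $z,z^2,\dots,z^d$ and $z$ respectively. Then

$$\sum_{w=0}^{w^*}B(w)z^w=\Xi\cdot\Pr\big[\,|c|\le L,\ \mathrm{wt}(c)+U\le w^*\big].$$

We have $\mathbb Ec_j=1/(e^{j/s}-1)\le s/j$ and $\mathbb EU\le s$. Consequently $\mathbb E|c|\le s(\lambda+1)$ and $\mathbb E[\mathrm{wt}(c)+U]\le s(d+1)$. By Markov's inequality, the probability above is at least

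$$1-\frac{\lambda+1}{\lambda+3}-\frac1{\lambda+3}=\frac1{\lambda+3}.$$

For large $d$ we have $s^2/(\lambda+3)>d\sigma$. Comparison with (7) shows that $Ns^2B(w)>K(w)$ for some $w\le w^*$, so a nonzero solution exists.

This solution is also allowed for $w=w^*$, and the algorithm solves that one system by Gaussian elimination. Since $w^*=O(d^2)$, and the number of partitions of $w$ is $e^{O(\sqrt w)}$, the time is as claimed.

*Vanishing.* Let $\kappa(f)\le\Lambda$. By Lemma 2 and (6), the function $Q(\mathbf Y(f))$ has order at least $m_a(f(P_a))$ at $P_a$. These orders sum to at least

$$s\big(N\ln\sigma-\kappa(f)\big)-N\ \ge\ s\,(k\lambda+N\ln\lambda-N).$$

By (4), and because $w^*\le2sd\lambda$ for large $d$, its pole divisor has degree at most

$$\Theta+ks(\lambda+4)+4gw^*\ \le\ s\,(k\lambda+14N).$$

When $\ln\lambda>15$, the zeros outnumber the poles, so the function is zero. ∎

Note that $Q$ depends on the received word only through the array $(m_a(x))$.

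### B. The Search for Code A

**Lemma 3.** *For Code A, all messages with $Q(\mathbf Y(f))=0$ can be listed in time $p^{O(d)}$.*

*Proof.* Starting from $Q$, repeatedly differentiate with respect to the highest-indexed variable $Y_j$ that is present. The degree is less than $p$, so every polynomial obtained is nonzero. After at most $2d$ steps, the result lies in $\mathbb F_p[X]$.

For each solution $f$, this sequence therefore contains a polynomial $Q'(Y_0,\dots,Y_j)$ such that

$$Q'(\mathbf Y(f))=0,\qquad S:=\frac{\partial Q'}{\partial Y_j}(\mathbf Y(f))\ne0 .$$

The polynomial $S$ has degree at most $3Nd<p^2-1$. Hence $S(x_0)\ne0$ for some $x_0\in\mathbb F_{p^2}^*$.

Write $f=\sum_if_iT^i$ with $T=X-x_0$, and let $f_{<i}$ be its truncation modulo $T^i$. For $l\le j<i$,

$$Y_l(f)-Y_l(f_{<i})=\binom il x_0^l\,f_i\,T^{i-l}+O(T^{i-l+1}).$$

Expanding $Q'$ about $\mathbf Y(f)$ shows that the coefficient of $T^{i-j}$ in $Q'(\mathbf Y(f_{<i}))$ is

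$$-S(x_0)\binom ij x_0^j\,f_i .$$

The factor multiplying $f_i$ is nonzero for $i\le k<p$, and it is determined by $x_0$ and $f_0,\dots,f_j$. So $f$ is determined by $Q'$, $x_0$ and $f_0,\dots,f_j$. There are at most $2d\,p^{2d+4}$ such choices. Try them all and test each result. ∎

### C. The Search for Code B

Here $p$, $q$ and $d$ are constants, and the expansions are taken at $P_0$. A *predictor* is a polynomial-time rule that, given the coefficients preceding a block, proposes at most $q^d$ contents for that block. A function *follows* the predictor if its true content is among the proposals for every block.

**Lemma 4.** *From $Q$ one can compute $\mathrm{poly}(N)$ predictors such that every $f\in\mathcal L(kP_\infty)$ with $Q(\mathbf Y(f))=0$ follows one of them.*

*Proof.* Let $D\le2d<p$ be the degree of $Q$. We may assume $D\ge1$. Put $Q_\alpha=\partial^\alpha Q/\alpha!$. For a solution $f$, define

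$$\nu_l=\min_{|\alpha|=l}\ \mathrm{ord}_{P_0}\,Q_\alpha(\mathbf Y(f)),\qquad 0\le l\le D .$$

Then $\nu_0=\infty$, every $\nu_l$ is nonnegative, and $\nu_D\le\Theta$.

The concave function $i\mapsto\min_l(\nu_l+li)$ has fewer than $D$ breakpoints. Apart from fewer than $D$ exceptional blocks, each block therefore lies in an interval on which one value $l\ge1$ is the unique minimizer. For this value, $\nu_l\le\Theta+Dk$.

Fix such an interval. Let $\mathbf 1_j$ denote the $j$th unit vector. Choose $\beta$ with $|\beta|=l-1$ such that $Q_{\beta+\mathbf 1_j}(\mathbf Y(f))$ has order $\nu_l$ for some $j$.

For $i$ in the interval, put $\zeta=\mathbf Y(f_{<i})-\mathbf Y(f)$, where $f_{<i}$ is the truncated power series. Since $\omega=(1+O(T))\,dT/T$,

$$\zeta_j=-f_i\,\frac{i^j}{j!}\,T^i+O(T^{i+1}).$$

Taylor's formula gives

$$Q_\beta(\mathbf Y(f_{<i}))=\sum_\alpha\binom{\beta+\alpha}{\beta}Q_{\beta+\alpha}(\mathbf Y(f))\,\zeta^\alpha .$$

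If $|\alpha|\ne1$, put $l'=l-1+|\alpha|$. The corresponding term has order at least $\nu_{l'}+l'i-(l-1)i$. This exceeds $\nu_l+i$, because $l$ is the unique minimizer. Writing $[T^m]$ for the coefficient of $T^m$, we obtain

$$[T^{\nu_l+i}]\,Q_\beta(\mathbf Y(f_{<i}))=-\chi(i)\,f_i, \tag{8}$$

where

$$\chi(i)=\sum_{j=0}^d(\beta_j+1)\Big([T^{\nu_l}]\,Q_{\beta+\mathbf 1_j}(\mathbf Y(f))\Big)\frac{i^j}{j!}.$$

Since $\beta_j+1\le D<p$, the polynomial $\chi$ is nonzero. Its degree is at most $d$, so it vanishes at no more than $d$ indices of a block. At every other index, (8) determines $f_i$ from the earlier coefficients.

A predictor is specified by the intervals, the triple $(\nu_l,\beta,\chi)$ for each interval, and the positions and contents of the exceptional blocks. There are $N^{O(D)}$ choices. Each requires only power-series arithmetic to precision $O(N)$. ∎

**Lemma 5.** *With probability $1-2^{-\Omega(N^2)}$ over $\Psi$, Step 3 for Code B runs in polynomial time for every received word.*

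*Proof.* Fix $Q$ and a predictor. Extend prefixes block by block, keeping the proposals that obey the encoding rules. A retained prefix is determined by its information symbols. In a block that is not wide, it has at most one retained extension.

In a wide block, each prefix causes at most $q^d$ queries to $\Psi$, one for each proposed value of the information symbols. Distinct prefixes cause distinct queries. Call a query *successful* if its answer matches the checks of a proposal with those information symbols. It then yields at most one retained extension.

For the first $N^2q^d$ queries, the conditional probability of success is at most $q^{d-h}$. The empty prefix and each success lead to at most $q^d$ queries in the next wide block. So if there are $m=N^2$ successes, they occur within the first $mq^d$ queries. This has probability at most

$$\binom{mq^d}{m}q^{(d-h)m}\le(e\,q^{2d-h})^m=(e/q)^m\le2^{-N^2}.$$

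There are at most $(d+1)^{qN}=2^{O(N)}$ multiplicity arrays, each with polynomially many predictors. By a union bound, with the stated probability every search has fewer than $N^2$ successes. Each search then takes polynomial time, and its results are tested against $Q$. By Lemma 4, no message satisfying the equation is missed. ∎

Fix such a function $\Psi$ from now on.

### D. Step 1

**Lemma 6.** *Encoding of Code A and Step 1 each take time $O(n)$. Any output of Step 1 is the unique ML message. Averaged over the scramblers, Step 1 fails to stop with probability $e^{-\Omega(n/\ln n)}$.*

*Proof.* Two $m$-bit integers can be multiplied in $O(m)$ word operations [19, §4.3.3]. By Kronecker substitution, polynomials of degree $m\le O(p)$ over $\mathbb F_p$ can be multiplied in time $O(m\log p)$. By Bluestein's reduction, a Fourier transform of length $p-1$ takes time $O(N\log p)=O(n)$.

Encoding uses one transform. Correcting $\tau$ errors uses a constant number of transforms and the fast Euclidean algorithm in degree $2\tau$ [20]. The latter costs $O(\tau\log^2p)=O(n)$. The clear decisions are found by choosing the heaviest digits from the table.

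Suppose Step 1 outputs $f$, and let $f'\ne f$. The two messages differ in at least $N-k-\tau$ frames where $f$ agrees with a clear decision. In each such frame, the weight of $f'$ is at most $2e^{-\gamma b/2}$ times that of $f$. They differ in at most $\tau$ other frames. There the ratio is at most $e^{O(b)}$, because every positive weight is at least $e^{-O(b)}$. Since $N-k=\Omega(N)$ and $\tau=o(N)$, it follows that $\kappa(f')>\kappa(f)$.

The scrambled symbols are independent and uniform. If the true symbol is not a clear decision, then $\pi^{-\rho}-1\ge\rho e^{-\gamma b/2}$ for that frame. By (2), this has probability at most $e^{-\gamma b/2}/\rho$. Step 1 stops whenever there are at most $\tau$ such frames. The remaining probability is at most

$$\binom N{\tau+1}\big(e^{-\gamma b/2}/\rho\big)^{\tau+1}=e^{-\Omega(b\tau)}=e^{-\Omega(n/\ln n)}.\qquad∎$$

### E. The Error Exponent

**Lemma 7.** *For either code and every message, the error probability averaged over the scramblers is at most*

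$$2q\,(8\ln^5d)^N\,d^{-\rho(N-k)} .$$

*Proof.* Let $f$ be transmitted. By Theorem 3 and Lemma 6, the decoder is correct if $\kappa(f)\le\Lambda$ and $f$ is the unique ML message.

The scrambled symbols $x_a=u_af(P_a)+v_a$ are independent and uniform. So (2) gives $\mathbb Ee^{\rho\kappa(f)}\le2^N$, and hence

$$\Pr[\kappa(f)>\Lambda]\le2^N(\ln d)^{5N}d^{-\rho(N-k)} .$$

Now condition on all the $x_a$ and $y_a$. The $u_a$ remain independent and uniform. Suppose $f'$ differs from $f$ exactly on a set $S$ of frames. Its scrambled symbols on $S$ are then independent and uniform on $\mathbb F_q\setminus\{x_a\}$. By Markov's inequality,

$$\Pr[\kappa(f')\le\kappa(f)]\le\prod_{a\in S}\frac1{(q-1)\,\pi(x_a|y_a)}\le(q-1)^{-|S|}e^{\kappa(f)} .$$

By the Singleton bound, at most $q^{|S|-(N-k)+1}$ messages correspond to $S$. Summing over $S$, the conditional probability that $f$ is not the unique ML message is at most

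$$\min\big\{1,\ 4^Nq^{1-(N-k)}e^{\kappa(f)}\big\}.$$

Bound this minimum by the $\rho$th power of its second entry, and average. The result is at most $q\,8^Nq^{-\rho(N-k)}$. Since $d\le q$, the lemma follows. ∎

*Proof of Theorems 1 and 2.* By Markov's inequality, all but an $O(1/n)$ fraction of the scramblers satisfy the probability bounds of Lemmas 6 and 7 within a factor $n$, on average over the messages and for every $W\in\mathcal W$. Fix such a choice.

By (3), $(N-k)\ln q=n(r-R+o(1))$. Also $N\ln\ln d=o(n)$. The error probability $P_e$ therefore satisfies

$$-\frac1n\ln P_e\ \ge\ \rho(r-R)\,\frac{\ln d}{\ln q}-o(1).$$

The ratio $\ln d/\ln q$ tends to $1$ for Code A and to $1/2$ for Code B. Together with (1), this gives both exponents.

For Code A, $n=\Theta(p\ln p)$, so Steps 2 and 3 take time $p^{O(d)}=e^{O(n/\ln^2n)}$. They are reached with probability $e^{-\Omega(n/\ln n)}$. Hence

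$$\mathbb E\,\mathsf T^j\le O(n^j)+e^{-\Omega(n/\ln n)+O(jn/\ln^2n)}=O(n^j).$$

For Code B, $d$ is constant. Step 2 takes polynomial time by Theorem 3, and Step 3 does so by Lemma 5. ∎

## V. Error-Exponent Comparison

Consider a single channel with positive dispersion $V$, and let $\Delta=C-R$. As $\Delta\to0$, the reliability function equals $E_r(R)$ and is asymptotic to $\Delta^2/(2V)$. The exponents of Forney and of Blokh and Zyablov are

$$E_F(R)=\max_{R\le r\le C}\Big(1-\frac Rr\Big)E_r(r),\qquad E_{BZ}(R)=\max_{R\le r<C}\frac{r-R}{\int_0^r dx/E_r(x)} .$$

Put $r=C-\theta\Delta$. To leading order, the two objectives are $(1-\theta)\theta^2\Delta^3/(2VC)$ and $(1-\theta)\theta\,\Delta^2/(2V)$. Maximizing over $\theta$ gives the first two rows below.

| Scheme | Decoding time | Exponent near capacity |
|---|---|---|
| Two-stage [4] | polynomial | $2\Delta^3/(27VC)$ |
| Multilevel [5], [6] | linear | $\Delta^2/(8V)$ |
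| Theorem 2 | polynomial | $\Delta^2/(4V)$ |
| Theorem 1 | linear in expectation | $\Delta^2/(2V)$ |
| Upper bound for any code [3] | unrestricted | $\Delta^2/(2V)$ |

For a fixed, very small error probability, the required length is inversely proportional to the exponent. Theorem 1 thus shortens the transmission by a factor tending to $4$ relative to multilevel concatenation. Relative to the two-stage scheme, the fact is about $27C/(4\Delta)$, which is unbounded near capacity.

Theorem 2 does not improve on $E_{BZ}$ at very low rates, where $E_{BZ}(R)$ approaches $E_r(0)$.

## VI. Conclusions

Splitting a message into frames of logarithmic length need not reduce its reliability. When the receiver pools the soft information of all frames, a two-stage code with a Reed–Solomon outer code attains the random-coding exponent at every rate below capacity, with bounded mean work per bit. With a worst-case polynomial time limit, half of that exponent is attained.

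The results are asymptotic. Their constants are far too large for practical use, and the scramblers and the function $\Psi$ are chosen at random. Whether the full exponent can be attained in worst-case polynomial time remains open. The factor $1/2$ here arises because the usable derivative order is limited by $N/g$, which is asymptotically below $\sqrt q$ for curves over a fixed field.
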